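\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\FF{\mathbb F}
\def\HH{\mathcal H}
\def\B{\mathcal B}
\def\R{\mathcal R}
\def\Inv{\operatorname{Inv}}
\def\Ind{\operatorname{Ind}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\begin{document}

\title[$K$-theory of groups acting on buildings]
{$K$-theory of complete Kac--Moody groups and other groups acting on buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture for every locally compact group acting properly and Weyl-transitively on a locally finite building of arbitrary type, and in particular for all complete Kac--Moody groups over finite fields. This describes the $K$-theory of their reduced $C^*$-algebras through the representations of the parahoric subgroups. The proof goes through the rapid decay property. We also show that a unimodular group acting properly and cocompactly on a building has rapid decay if and only if the stabilizers of the Euclidean residues have it, which gives further cases of the conjecture for discrete groups.
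\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group. One would like to compute $K_*(C_r^*(G))$ from the representation theory of the compact subgroups of $G$. If $G$ is almost connected with maximal compact subgroup $K$, this has been achieved: Chabert, Echterhoff and Nest \cite{CEN} identified $K_*(C_r^*(G))$ with the $K$-equivariant $K$-theory of the tangent space of $G/K$, and Echterhoff and Pfante \cite{EP} expressed the latter by the representations of a double cover of $K$. In this paper we take up the same problem for the totally disconnected counterparts of simple Lie groups, where the place of $G/K$ is taken by a building $X$ with Weyl group $W$.

Such a computation rests on the Baum--Connes conjecture \cite{BCH}, which asserts that the assembly map
$$K_*^{\mathrm{top}}(G)\to K_*(C_r^*(G))$$
is bijective. Counterexamples among discrete groups have recently been announced \cite{OAI}, so it has to be verified class by class. For groups acting properly on buildings, injectivity is due to Kasparov and Skandalis \cite{KS}. Surjectivity was proved by Lafforgue for reductive groups over local fields, where $W$ is affine \cite{Laf1}, and for word hyperbolic $W$ \cite{Laf2}. For right-angled $W$ it follows from the theorem of Higson and Kasparov \cite{HK}. To our knowledge it was open for general $W$. The main examples are the complete Kac--Moody groups over finite fields (see \cite{Mar}), many of which have Kazhdan's property (T) \cite{DJ}.

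To state the results, let $X$ be the set of chambers of a building of type $(W,S)$, with Weyl distance $\delta:X\times X\to W$. We assume that $S$ is finite and that the panels have bounded finite size. Groups are second countable and locally compact, and a \emph{proper action} is a type preserving action with compact open chamber stabilizers. An action is \emph{cocompact} if it has finitely many orbits in $X$, and \emph{Weyl-transitive} if it is transitive on $\{(a,b):\delta(a,b)=w\}$ for each $w\in W$. Following \cite{CM}, we call $W$ \emph{affine-free} if its diagram has no irreducible affine subdiagram of rank at least $3$.

\begin{theorem}\label{thm-main}
Suppose that $G$ acts properly on $X$ and that one of the following holds:
\begin{enumerate}
\item The action is Weyl-transitive.
\item $W$ is affine-free, $G$ is unimodular, and the chamber stabilizers have bounded Haar measure.
\item $X$ is thick, every irreducible affine subdiagram of rank at least $3$ is of type $\tilde A_2$, and $G$ is discrete, torsion-free and cocompact.
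\end{enumerate}
Then $G$ and all its open subgroups have the rapid decay property {\rm(RD)} and satisfy the Baum--Connes conjecture.
\end{theorem}

Part (i) puts no restriction on $W$. It covers every group with a Tits system $(B,N)$ of finite rank in which $B$ is compact and open, hence \emph{all complete Kac--Moody groups over finite fields}. For these groups $K_*(C_r^*(G))$ is therefore computed by a complex built from the representation rings of the parahoric subgroups (see Corollary \ref{cor-K}).

Call $J\subseteq S$ \emph{Euclidean} if all its irreducible components are affine of rank at least $3$. The empty set is allowed. A residue is Euclidean if its type is. Parts (ii) and (iii) come from the following local-to-global principle and its proof.

\begin{theorem}\label{thm-local}
Let $G$ be a unimodular group acting properly and cocompactly on $X$. Then $G$ has {\rm(RD)} if and only if the stabilizer of every Euclidean residue has {\rm(RD)}. In that case $G$ satisfies the Baum--Connes conjecture.
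\end{theorem}

The passage from (RD) to $K$-theory is Lafforgue's theorem \cite{Laf1}. Our contribution is (RD), and it has two sources. The first is geometric: the three sides of any triangle in any building pass within bounded distance of a common Euclidean residue (Theorem \ref{thm-centre}). This is a relative centroid property in the sense of Sapir \cite{Sap}. For the Coxeter complex of an affine-free group it follows from work of Caprace and M\"uhlherr \cite{CM}. The second is a Haagerup inequality for the Iwahori--Hecke algebra of an arbitrary Coxeter group of finite rank (Theorem \ref{thm-hecke}), which Caspers, Klisse and Larsen \cite{CKL} had obtained for right-angled groups. Both use the solution by Chen and Hu \cite{CH} of Lusztig's boundedness conjecture \cite{Lus}, of which we include a proof. For discrete $G$, and $W$ hyperbolic relative to its affine parabolic subgroups, the reduction in Theorem \ref{thm-local} can also be obtained from \cite{Cap2} and \cite{DS}.

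After some preliminaries we prove Theorem \ref{thm-local} in \S\ref{sec-main}. Weyl-transitive actions are treated in \S\ref{sec-KM}, and the other two cases of Theorem \ref{thm-main} in \S\ref{sec-discrete}. Two combinatorial statements, Theorem \ref{thm-centre} and Proposition \ref{prop-folds}, are used along the way and proved in \S\ref{sec-triangles}, which depends only on \S\ref{sec-prel}.

\section{Some preliminaries on Coxeter groups and buildings}\label{sec-prel}

Our general references are \cite{Hum} and \cite{AB}. Let $\ell$ be the length function of $(W,S)$. The group $W$ acts on the real vector space with basis $(\alpha_s)_{s\in S}$ and preserves the form $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. We write $\Phi$ for the set of roots and $\Phi^+$ for the positive ones. For $J\subseteq S$, the roots of $W_J=\langle J\rangle$ form the set $\Phi_J$ of all roots with support in $J$. The support of a root is connected.

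A root $\alpha$ defines the \emph{half-space}
$$H_\alpha=\{w\in W: w^{-1}\alpha>0\},$$
so that $wH_\alpha=H_{w\alpha}$ and $H_{-\alpha}=W\smallsetminus H_\alpha$. Put
$$\Inv(w)=\{\alpha\in\Phi^+: w\notin H_\alpha\},\qquad M(u,w)=\Inv(u)\cap\Inv(w).$$
Then $|\Inv(w)|=\ell(w)$ and
\begin{equation}\label{eq-length}
\ell(u^{-1}w)=\ell(u)+\ell(w)-2|M(u,w)|.
\end{equation}
We write $sw<w$, and call $s$ a \emph{descent} of $w$, if $\ell(sw)<\ell(w)$. This is equivalent to $\alpha_s\in \Inv(w)$. Every $w$ is uniquely a product $w_Jx$ with $w_J\in W_J$ and $x$ of minimal length in $W_Jw$, and $\Inv(w_J)=\Inv(w)\cap\Phi_J$.

Two roots $\alpha,\beta$ \emph{cross} if the four sets $H_{\pm\alpha}\cap H_{\pm\beta}$ are non-empty. Two half-spaces are \emph{nested} if one contains the other. We need the following facts.
\begin{itemize}
\item[(R1)] $H_\alpha$ and $H_\beta$ are nested if and only if $(\alpha,\beta)\geq1$. Hence $\alpha$ and $\beta$ cross if and only if $|(\alpha,\beta)|<1$ \cite{BH}.
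\item[(R2)] There is a number $N$, fixed from now on, such that any set of pairwise crossing roots has at most $N$ elements \cite{NR}.
\item[(R3)] (Parallel wall theorem \cite{BH}.) There is a constant $\kappa$ with the following property. If $t$ is a reflection and $\ell(w^{-1}tw)>\kappa$, then some half-space contains all $x$ with $x^{-1}tx\in S$, but does not contain $w$.
\end{itemize}

Now let $X$ be a building of type $(W,S)$, with gallery metric $d=\ell\circ\delta$. If $\delta(a',a)=s$, then $\delta(a',c)$ is $s\delta(a,c)$ or $\delta(a,c)$, and the second case can occur only if $s$ is a descent of $\delta(a,c)$. Following a minimal gallery from $a$ to $b$, one obtains for every chamber $m$:
\begin{equation}\label{eq-subword}
\text{$\delta(m,a)^{-1}\delta(m,b)$ is given by a subword of a reduced word for $\delta(a,b)$.}
\end{equation}
For $E\geq0$ we define the approximate interval
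$$[a,b]_E=\{m\in X: d(a,m)+d(m,b)\leq d(a,b)+E\}.$$
By (\ref{eq-length}) and (\ref{eq-subword}),
\begin{equation}\label{eq-excess}
m\in[a,b]_E\quad\text{whenever}\quad E\geq 2\,|M(\delta(m,a),\delta(m,b))|.
\end{equation}

A residue $R$ of type $J$ is a building of type $(W_J,J)$. The nearest point projection $p_R:X\to R$ does not increase distances. For $m\in R$ and $w=\delta(m,a)$ we have $\delta(m,p_Ra)=w_J$ and $\delta(p_Ra,a)=w_J^{-1}w$.

The shortening argument in the next proof is due to Noskov \cite{Nos}.

\begin{lemma}\label{lem-interval}
For each $E$ there is a constant $C$ such that $|[a,b]_E|\leq C(1+d(a,b))^N$ for all $a,b\in X$. Moreover, $[a,b]_E$ lies within distance $\kappa E$ of $[a,b]_0$.
\end{lemma}

\begin{proof}
Let $x=\delta(a,b)$. The set $[a,b]_0$ lies in an apartment, and $m\mapsto\Inv(\delta(a,m))$ maps it injectively to subsets of $\Inv(x)$. Order $\Inv(x)$ by inclusion of half-spaces. These half-spaces all contain $1$ and miss $x$, so incomparable roots cross. By (R2) and Dilworth's theorem, $\Inv(x)$ is a union of $N$ chains. An inversion set meets each chain in an initial segment. Thus $|[a,b]_0|\leq(1+\ell(x))^N$.

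Since the panels have bounded size, it remains to prove the second assertion. It suffices to replace any non-minimal gallery by a shorter one with the same ends whose $\kappa$-neighbourhood contains the old one. Take a shortest non-minimal subgallery $c_0,\dots,c_r$, of type $(s_1,\dots,s_r)$. By the exchange condition, $s_1\cdots s_{r-1}=s_2\cdots s_r$. Identify an apartment containing $c_0,\dots,c_{r-1}$ with $W$ so that $c_i=s_1\cdots s_i$ for $i<r$, and put $t=s_1$. Then $tc_1=c_1s_1$ and $tc_{r-1}=c_{r-1}s_r$. The minimal gallery $c_1,\dots,c_{r-1}$ stays in every half-space containing its ends, so (R3) gives $d(c_i,tc_i)\leq\kappa$ for $1\le i\le r-1$. We replace $c_0,\dots,c_r$ by
$$c_0=tc_1,\ tc_2,\ \dots,\ tc_{r-1},\ c_r,$$
where the last two chambers are equal or $s_r$-adjacent.
\end{proof}

\section{The main result}\label{sec-main}

Throughout this section $G$ is a unimodular group with Haar measure $\mu$ which acts properly on $X$. We fix a chamber $o$ and use the length function $L(g)=d(o,go)$. The group $G$ has \emph{property} (RD) if there is a polynomial $P$ such that
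$$\|\lambda(f)\|\leq P(r)\|f\|_2$$
for all $f\in C_c(G)$ supported in $\{L\leq r\}$, where $\lambda$ is the left regular representation. This does not depend on $o$, and it passes to open subgroups.

Here is the geometric input, whose proof we postpone to \S\ref{sec-triangles}.

\begin{theorem}\label{thm-centre}
There is a constant $E$, depending only on $(W,S)$, such that for any three chambers $a,b,c\in X$ some Euclidean residue meets each of $[a,b]_E$, $[b,c]_E$ and $[c,a]_E$.
\end{theorem}

To use it, we translate (RD) into an inequality for triangles. Let $Y$ be a $G$-set with compact open stabilizers. For an invariant function $\phi:Y\to[0,\infty]$ put
$$\int_{G\backslash Y}\phi=\sum_{y\in G\backslash Y}\frac{\phi(y)}{\mu(G_y)}.$$
By unimodularity this is independent of the choice of representatives. If $\pi:Y\to Z$ is an equivariant map between two such sets, the orbit of $y$ under $G_{\pi(y)}$ has $\mu(G_{\pi(y)})/\mu(G_y)$ elements. Hence
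\begin{equation}\label{eq-fubini}
\int_{G\backslash Y}\phi=\int_{G\backslash Z}\Big(z\mapsto\sum_{\pi(y)=z}\phi(y)\Big).
\end{equation}
A \emph{kernel} is a $G$-invariant function $F$ on $X\times X$. It has \emph{propagation at most $r$} if $F(a,b)=0$ for $d(a,b)>r$. We put $\|F\|_2^2=\int_{G\backslash X^2}|F|^2$.

\begin{definition}
Let $P$ be a polynomial. The action of $G$ on $X$ satisfies $(\Delta_P)$ if
$$\int_{G\backslash X^3}F_1(a,b)F_2(b,c)F_3(c,a)\leq P(r)\,\|F_1\|_2\|F_2\|_2\|F_3\|_2$$
for all $r$ and all non-negative kernels $F_i$ of propagation at most $r$ with $\|F_i\|_2<\infty$.
\end{definition}

The next two lemmas are versions of standard reductions; compare \cite{Laf0, CR, CPS}.

\begin{lemma}\label{lem-square}
Let $A$ be a $C^*$-algebra with a faithful bounded trace $\tau$, and put $\|f\|_2=\tau(f^*f)^{1/2}$. Let $(A_r)_{r\geq0}$ be an increasing family of self-adjoint subspaces with $A_rA_r\subseteq A_{2r}$. Suppose that
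$$|\tau(f_1f_2f_3)|\leq C(1+r)^n\|f_1\|_2\|f_2\|_2\|f_3\|_2$$
for all $r$ and all $f_i\in A_r$. Then $\|f\|\leq4^nC(1+r)^n\|f\|_2$ for $f\in A_r$.
\end{lemma}

\begin{proof}
Put $h_0=f$ and $h_k=h_{k-1}^*h_{k-1}\in A_{2^kr}$. The hypothesis for $h_{k-1}^*,h_{k-1},h_k$ gives
$$\|h_k\|_2\leq 2^{kn}C(1+r)^n\|h_{k-1}\|_2^2.$$
As $\tau$ is faithful, $\|h_k\|_2^{1/2^k}\to\|f\|$. Now use $\sum_{k\geq1}2^{-k}=1$ and $\sum_{k\geq1}k2^{-k}=2$.
\end{proof}

\begin{lemma}\label{lem-kernel}
If the action satisfies $(\Delta_P)$ for some $P$, then $G$ has {\rm(RD)}. The converse holds if the action is cocompact.
\end{lemma}

\begin{proof}
Let $B=G_o$. The kernels of finite propagation supported on $Go\times Go$ form a $*$-algebra of bounded operators on $\ell^2(Go)$. By (\ref{eq-fubini}), $\tau(F)=F(o,o)/\mu(B)$ is a trace with $\tau(F^*F)=\|F\|_2^2$. It is faithful on the norm closure, because all these operators commute with $G$. For non-negative kernels, $\tau(F_1F_2F_3)$ is the left side of $(\Delta_P)$. So Lemma \ref{lem-square} gives a polynomial $P'$ with $\|F\|\leq P'(r)\|F\|_2$ for kernels of propagation at most $r$ in this algebra.

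Let $f\in C_c(G)$ be supported in $\{L\leq r\}$. The operator $\lambda(f)$ is unitarily equivalent to the integral operator on $L^2(G)$ given by $(g,h)\mapsto f(g^{-1}h)$. Cut this operator into blocks along $L^2(G)=\bigoplus_{gB}L^2(gB)$, and let $F(go,ho)$ be the Hilbert--Schmidt norm of the block $(gB,hB)$. Then $F$ is a kernel of propagation at most $r$ with $\|F\|_2=\|f\|_2$, and $\|\lambda(f)\|\leq\|F\|$. This proves (RD).

For the converse let $o_1,\dots,o_n$ represent the orbits in $X$, and put $\mu_i=\mu(G_{o_i})$. A kernel $F$ of propagation at most $r$ gives functions $F^{ij}(g)=F(o_i,go_j)$ supported in $\{L\leq r+\mathrm{const}\}$, and $\|F\|_2^2=\sum(\mu_i\mu_j)^{-1}\|F^{ij}\|_2^2$. The left side of $(\Delta_P)$ equals
$$\sum_{i,j,k}(\mu_i\mu_j\mu_k)^{-1}(F_1^{ij}*F_2^{jk}*F_3^{ki})(1),$$
and each convolution is bounded by $\|\lambda(F_1^{ij})\|\,\|F_2^{jk}\|_2\|F_3^{ki}\|_2$.
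\end{proof}

The stabilizer $G_R$ of a residue $R$ contains the stabilizers of the chambers of $R$. It is therefore open and unimodular, and we equip it with the restriction of $\mu$.

\begin{proposition}\label{prop-local}
Suppose that there is one polynomial $P$ such that the action of $G_R$ on $R$ satisfies $(\Delta_P)$ for every Euclidean residue $R$. Then $G$ has {\rm(RD)}.
\end{proposition}

\begin{proof}
Let $\R$ be the set of Euclidean residues, and let $E$ be as in Theorem \ref{thm-centre}. By Lemma \ref{lem-interval} there is a polynomial $Q\geq1$ such that at most $Q(r)$ residues meet $[a,b]_E$ when $d(a,b)\leq r$.

Let $F$ be a non-negative kernel of propagation at most $r$ with $\|F\|_2<\infty$. Put $F^R(a,b)=F(a,b)$ if $R$ meets $[a,b]_E$, and $F^R(a,b)=0$ otherwise. For $a',b'\in R$ put
$$\bar F^R(a',b')=\Big(\sum_{p_Ra=a',\ p_Rb=b'}F^R(a,b)^2\Big)^{1/2}.$$
This is a $G_R$-invariant kernel on $R$ of propagation at most $r$. The $G$-orbits in $X^k\times\R$ are the $G_R$-orbits in $X^k$, where $R$ runs through representatives for $G\backslash\R$. So (\ref{eq-fubini}) gives
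\begin{equation}\label{eq-norms}
\sum_{R\in G\backslash\R}\|\bar F^R\|_2^2=\int_{G\backslash X^2}\sum_{R\in\R}(F^R)^2\leq Q(r)\|F\|_2^2.
\end{equation}

Now take three such kernels. For any three matrices we have $|\operatorname{Tr}(A_1A_2A_3)|\leq\prod_i\|A_i\|_{HS}$. We use first Theorem \ref{thm-centre}, then this inequality on each fibre of the projection $X^3\to R^3$, and then $(\Delta_P)$:
\begin{align*}
\int_{G\backslash X^3}F_1(a,b)F_2(b,c)F_3(c,a)
&\leq\sum_{R\in G\backslash\R}\int_{G_R\backslash X^3}F_1^R(a,b)F_2^R(b,c)F_3^R(c,a)\\
&\leq\sum_{R\in G\backslash\R}\int_{G_R\backslash R^3}\bar F_1^R(a',b')\bar F_2^R(b',c')\bar F_3^R(c',a')\\
&\leq P(r)\sum_{R\in G\backslash\R}\|\bar F_1^R\|_2\|\bar F_2^R\|_2\|\bar F_3^R\|_2.
\end{align*}
By the Cauchy--Schwarz inequality and (\ref{eq-norms}), the last sum is at most $Q(r)^{3/2}\prod_i\|F_i\|_2$. Apply Lemma \ref{lem-kernel}.
\end{proof}

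We turn to $K$-theory. Consider the following conditions from \cite{KS} on a metric space $(Y,\varrho)$ and a number $\epsilon>0$.
\begin{itemize}
\item[(G)] For $x,y\in Y$ and $0\leq t\leq\varrho(x,y)$ there is $z$ with $\varrho(x,z)\leq t+\epsilon$ and $\varrho(z,y)\leq\varrho(x,y)-t+\epsilon$.
\item[(B1)] For each $r$ there is $r'$ such that $\varrho(x,y)+\varrho(z,t)\leq r$ and $\varrho(x,z)+\varrho(y,t)\geq r'$ imply $\varrho(x,t)+\varrho(y,z)\leq\varrho(x,z)+\varrho(y,t)+2\epsilon$.
\item[(B2)] For $x,y\in Y$ there is $m\in Y$ such that, for all $z$,
$$2\varrho(m,z)\leq\big(2\varrho(x,z)^2+2\varrho(y,z)^2-\varrho(x,y)^2\big)^{1/2}+4\epsilon.$$
\end{itemize}
An \emph{unconditional completion} is a Banach algebra completion of $C_c(G)$ in which $|f|\leq|g|$ implies $\|f\|\leq\|g\|$.

\begin{theorem}[Lafforgue \cite{Laf1}]\label{thm-laf}
Let $Y$ be a uniformly locally finite metric space which satisfies {\rm(G)} and {\rm(B2)} for some $\epsilon$ and {\rm(B1)} for every $\epsilon$. Suppose that $G$ acts continuously, properly and isometrically on $Y$. If some unconditional completion of $C_c(G)$ is a subalgebra of $C_r^*(G)$ stable under holomorphic functional calculus, then $G$ satisfies the Baum--Connes conjecture.
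\end{theorem}

The following application is familiar for discrete groups \cite{Laf0, CR}. We check that it needs no discreteness.

\begin{proposition}\label{prop-BC}
If $G$ has {\rm(RD)}, then $G$ and all its open subgroups satisfy the Baum--Connes conjecture.
\end{proposition}

\begin{proof}
Open subgroups inherit all the hypotheses, so we only treat $G$. The Davis realization $|X|$ carries a $G$-invariant CAT(0) metric $\varrho$ \cite{Dav}. The centres of the chambers form a uniformly locally finite invariant subset $Y$, which is $\epsilon$-dense for some $\epsilon$. Conditions (G) and (B2) hold in $|X|$ without error terms, hence in $Y$ for this $\epsilon$. Applying (B2) in $|X|$ to the midpoint of $x$ and $t$ gives
$$\varrho(x,t)^2+\varrho(y,z)^2\leq\varrho(x,z)^2+\varrho(y,t)^2+\varrho(x,y)^2+\varrho(z,t)^2.$$
If $\varrho(x,y)+\varrho(z,t)\leq r$, then $|\varrho(x,z)-\varrho(y,t)|\leq r$, and so
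$$(\varrho(x,t)+\varrho(y,z))^2\leq(\varrho(x,z)+\varrho(y,t))^2+3r^2.$$
This implies (B1) for every $\epsilon$.

Put $\|f\|_{(s)}=\|(1+L)^sf\|_2$. Splitting $f$ along the level sets of $L$, we get from (RD) an $s>0$ with $\|\lambda(f)\|\leq C\|f\|_{(s)}$. By unimodularity the same bound holds for right convolution. Since $(1+L(gh))^{2s}\leq4^s\big((1+L(g))^{2s}+(1+L(h))^{2s}\big)$, it follows that
$$\|f*g\|_{(2s)}\leq C'\big(\|f\|_{(2s)}\|g\|_{(s)}+\|f\|_{(s)}\|g\|_{(2s)}\big).$$
So a multiple of $\|\cdot\|_{(2s)}$ defines an unconditional completion $\mathcal A$, which is a dense subalgebra of $C_r^*(G)$. For $f\in\mathcal A$ we have $\|f^n\|_{(s)}^2\leq\|f^n\|_{(2s)}\|f^n\|_2$ and $\|f^n\|_2\leq\|\lambda(f)\|^{n-1}\|f\|_2$. Therefore
$$\|f^{2n}\|_{(2s)}\leq2C'\|f^n\|_{(2s)}^{3/2}\big(\|\lambda(f)\|^{n-1}\|f\|_2\big)^{1/2}.$$
Taking $n$-th roots shows that the spectral radius of $f$ in $\mathcal A$ is at most $\|\lambda(f)\|$.

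Suppose that $1+f$ is invertible in the unitization of $C_r^*(G)$. By density there is $g\in\mathcal A$ such that $(1+f)(1+g)-1$ and $(1+g)(1+f)-1$ have $C^*$-norm less than $1$. Both products, and hence $1+f$, are then invertible in the unitization of $\mathcal A$. Thus Theorem \ref{thm-laf} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Property (RD) passes to the open subgroups $G_R$. Conversely, suppose that $G_R$ has (RD) for all Euclidean $R$. An element of $G$ which maps one chamber of $R$ to another lies in $G_R$, so $G_R$ is cocompact on $R$. By Lemma \ref{lem-kernel} this action satisfies $(\Delta_P)$ for some $P$. There are only finitely many orbits of residues, so one $P$ serves for all. Now apply Propositions \ref{prop-local} and \ref{prop-BC}.
\end{proof}

\section{Actions of Kac--Moody groups}\label{sec-KM}

In this section we treat Weyl-transitive actions, for which the kernels form a Hecke algebra. We need the following form of Lusztig's boundedness conjecture, proved in \S\ref{sec-triangles}.

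\begin{proposition}[Chen and Hu \cite{CH}]\label{prop-folds}
Let $s_1\cdots s_r$ be a reduced word and let $w_0,\dots,w_r\in W$. Suppose that for each $i\geq1$ either $w_i=s_iw_{i-1}$, or else $w_i=w_{i-1}$ and $s_iw_{i-1}<w_{i-1}$. Call $i$ a \emph{fold} in the second case. Then there are at most $N$ folds.
\end{proposition}

Choose real numbers $p_s$, with $p_s=p_t$ if $s$ and $t$ are conjugate. The Hecke algebra $\HH$ has a basis $(T_w)_{w\in W}$ with
\begin{equation}\label{eq-hecke}
T_sT_w=\begin{cases}T_{sw}+p_sT_w&\text{if $sw<w$,}\\ T_{sw}&\text{otherwise.}\end{cases}
\end{equation}
It has the involution $T_w^*=T_{w^{-1}}$ and the trace $\tau(\sum f(w)T_w)=f(1)$, and the $T_w$ are orthonormal with respect to $\tau$. So $\HH$ acts on $\ell^2(W)$ by left multiplication. The vector $T_1$ is cyclic for the right multiplications, so $\tau$ is faithful on the norm closure. Let $\HH_r$ be the span of the $T_w$ with $\ell(w)\leq r$.

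\begin{theorem}\label{thm-hecke}
There is a polynomial $P$ such that $\|f\|\leq P(r)\|f\|_2$ for all $f\in\HH_r$.
\end{theorem}

\begin{proof}
If all $p_s$ vanish, this is (RD) for $W$, which is known \cite{Fen, CR}. It also follows from Theorem \ref{thm-local} for the Coxeter complex, since the Euclidean $W_J$ have polynomial growth. Let $P_W$ be a polynomial for this case, and put $p=\max(1,\max_s|p_s|)$.

Fix a reduced word for every $x\in W$, and let $D(x)$ be the set of elements obtained by deleting at most $N$ of its letters. For $\ell(x)\leq r$ there are at most $(1+r)^N$ ways to do so. Expand $T_xT_y$ by applying (\ref{eq-hecke}) one letter at a time. Each term corresponds to a sequence as in Proposition \ref{prop-folds}, with $w_0=y$. Hence $T_xT_y$ is a sum of at most $(1+r)^N$ terms $cT_{x'y}$ with $x'\in D(x)$ and $|c|\leq p^N$. In particular
\begin{equation}\label{eq-sum}
\sum_z|\tau(T_xT_yT_z)|\leq p^N(1+r)^N.
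\end{equation}
Applying the same expansion to $T_zT_x$ and using that $\tau$ is a trace, we also get
\begin{equation}\label{eq-hol}
\tau(T_xT_yT_z)\neq0\ \Longrightarrow\ (xy)^{-1}\in D(z).
\end{equation}

Let $f,g,h\in\HH_r$, viewed as functions on $W$. Put $\tilde h(w)=\max\{|h(z)|:w\in D(z)\}$. Each $z$ contributes to at most $(1+r)^N$ values of $\tilde h$, so $\|\tilde h\|_2^2\leq(1+r)^N\|h\|_2^2$. By (\ref{eq-sum}), (\ref{eq-hol}) and (RD) for $W$,
\begin{equation}\label{eq-tri}
\begin{aligned}
|\tau(fgh)|&\leq p^N(1+r)^N\sum_{x,y}|f(x)|\,|g(y)|\,\tilde h((xy)^{-1})\\
&\leq p^N(1+r)^{3N/2}P_W(r)\,\|f\|_2\|g\|_2\|h\|_2.
\end{aligned}
\end{equation}
The theorem follows from Lemma \ref{lem-square}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}\,{\rm(i)}]
Let $B=G_o$ and normalize $\mu(B)=1$. All $s$-panels have the same size $q_s+1$. For a reduced word $w=s_1\cdots s_r$ there are $q_w=q_{s_1}\cdots q_{s_r}$ chambers $a$ with $\delta(o,a)=w$, and $B$ permutes them transitively. If $\delta(o,go)=w$, then
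$$\mu(BgB)=q_w=q_{w^{-1}}=\mu(Bg^{-1}B).$$
So $G$ is unimodular.

Let $T_w$ be $q_w^{-1/2}$ times the characteristic function of $\{(a,b):\delta(a,b)=w\}$. These kernels satisfy (\ref{eq-hecke}) with $p_s=q_s^{1/2}-q_s^{-1/2}$. By Weyl-transitivity, the kernels of propagation at most $r$ are exactly the elements of $\HH_r$, and $\tau(F)=F(o,o)$. Thus (\ref{eq-tri}) is the inequality $(\Delta_P)$. We conclude by Lemma \ref{lem-kernel} and Proposition \ref{prop-BC}.
\end{proof}

We now write down the resulting formula. For $J\subseteq S$ with $W_J$ finite, let $P_J$ be the stabilizer of the $J$-residue of $o$. This \emph{parahoric subgroup} is compact and open, and $P_\emptyset=B$. Let $R(P_J)$ be its representation ring and put
$$C_k=\bigoplus_{\substack{J_0\subsetneq\dots\subsetneq J_k\\ W_{J_k}\text{ finite}}}R(P_{J_0}).$$
The differential is $\sum_i(-1)^i\partial_i$, where $\partial_i$ omits $J_i$. On coefficients, $\partial_0$ is induction from $P_{J_0}$ to $P_{J_1}$ and the other $\partial_i$ are the identity. Let $H_k$ be the homology of this complex.

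\begin{corollary}\label{cor-K}
Let $G$ be totally disconnected and act properly and Weyl-transitively on $X$. There is a spectral sequence converging to $K_{k+l}(C_r^*(G))$, with $E^2_{k,l}=H_k$ for even $l$ and $E^2_{k,l}=0$ for odd $l$. Moreover,
$$K_i(C_r^*(G))\otimes\CC\cong\bigoplus_{k\equiv i\bmod2}H_k\otimes\CC.$$
If $W_J$ is infinite whenever $|J|\geq3$, then
$$K_0(C_r^*(G))\cong H_0\oplus H_2\quad\text{and}\quad K_1(C_r^*(G))\cong H_1.$$
\end{corollary}

\begin{proof}
The CAT(0) space $|X|$ is a cocompact universal proper $G$-space, so Theorem \ref{thm-main} gives
$$K_*(C_r^*(G))\cong KK_*^G(C_0(|X|),\CC).$$
The simplices of $|X|$ are the chains of finite residues. Their orbits correspond to the chains $J_0\subsetneq\dots\subsetneq J_k$, with stabilizer $P_{J_0}$. Since $KK_*^G(C_0(G/P_J),\CC)$ is $R(P_J)$ in even degrees and zero in odd degrees, the filtration by skeleta yields the spectral sequence.

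Voigt \cite{Voi} proved that for totally disconnected $G$ the complexification of $K_*^{\mathrm{top}}(G)$ is the cosheaf homology of the universal proper $G$-space. Here this is $H_*\otimes\CC$, which gives the second assertion.

In the last case $C_k=0$ for $k>2$, so the spectral sequence degenerates. The extension $0\to H_0\to K_0\to H_2\to0$ splits because $H_2\subseteq C_2$ is free.
\end{proof}

\begin{example}
Let $G$ be the complete Kac--Moody group over $\FF_q$ whose Cartan matrix has size $n\geq4$ and all off-diagonal entries equal to $-1$. Any three nodes span a diagram of type $\tilde A_2$. So $W$ is not affine, hyperbolic or right-angled, and $G$ has property (T) for large $q$ \cite{DJ}. The last formula of Corollary \ref{cor-K} applies. The summand $H_0$ of $K_0(C_r^*(G))$ is the colimit of the groups $R(P_J)$, $|J|\leq2$, under induction. The summand $H_2$ consists of the families $(x_{st})_{s\neq t}$ in $R(B)$ with
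$$x_{st}=-x_{ts},\qquad\sum_{t\neq s}x_{st}=0,\qquad\Ind_B^{P_{\{s\}}}x_{st}=0.$$
\end{example}

\section{Actions of discrete groups}\label{sec-discrete}

We now prove the two remaining parts of Theorem \ref{thm-main}, whose main interest lies in discrete groups.

\begin{proof}[Proof of Theorem \ref{thm-main}\,{\rm(ii)} and {\rm(iii)}]
If $W$ is affine-free, a Euclidean residue is a single chamber $m$. The action of $G_m$ on $\{m\}$ satisfies $(\Delta_P)$ with the constant $P=\mu(G_m)^{1/2}$. These constants are bounded, so (ii) follows from Propositions \ref{prop-local} and \ref{prop-BC}.

In case (iii) a Euclidean residue $R$ is a chamber or a finite product of thick $\tilde A_2$-buildings. Since $G_R$ is torsion-free, it acts freely on the vertices. Discrete groups acting freely and isometrically on the vertices of such a product have (RD). This is the theorem of Ramagge, Robertson and Steger \cite{RRS} for one factor, and of Talbi \cite{Tal} in general. Apply Theorem \ref{thm-local} and Proposition \ref{prop-BC}.
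\end{proof}

\begin{corollary}
Let $\Gamma$ be a discrete group acting properly on a building of affine-free type. If $\Gamma$ is cocompact or torsion-free, then every subgroup of $\Gamma$ satisfies the Baum--Connes conjecture. In the torsion-free case $K_*(C_r^*(\Gamma))$ is the compactly supported $K$-homology of $\Gamma\backslash|X|$, and $C_r^*(\Gamma)$ has no idempotents other than $0$ and $1$.
\end{corollary}

\begin{proof}
In both cases the chamber stabilizers have bounded order. The last sentence lists the usual consequences of the conjecture for torsion-free groups \cite{Val}.
\end{proof}

Valette conjectured that discrete groups acting properly and cocompactly on Euclidean buildings have (RD) \cite{Val}. Theorem \ref{thm-local} shows that nothing more is needed for other types.

\begin{corollary}
If Valette's conjecture holds for Euclidean buildings, then every discrete group acting properly and cocompactly on a building of any type has {\rm(RD)} and satisfies the Baum--Connes conjecture.
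\end{corollary}

\begin{remark}
We do not prove Valette's conjecture itself. Our results also concern only the Baum--Connes conjecture without coefficients. So they do not pass to arbitrary closed subgroups, and they say nothing about non-uniform Kac--Moody lattices.
\end{remark}

\section{Folds and triangles in buildings}\label{sec-triangles}

It remains to prove Proposition \ref{prop-folds} and Theorem \ref{thm-centre}. The idea of the first proof, to produce one more pairwise crossing root at each fold, is that of Chen and Hu \cite{CH}.

\begin{proof}[Proof of Proposition \ref{prop-folds}]
Put $v_i=s_1\cdots s_i$ and $a_i=v_iw_i$. We show by induction on $i$ that, if there are $k$ folds up to $i$, then $\Inv(v_i)\smallsetminus\Inv(a_i)$ contains a set $\B$ of $k$ pairwise crossing roots. By (R2) this suffices. If $i$ is not a fold, then $a_i=a_{i-1}$ and $\Inv(v_i)\supseteq\Inv(v_{i-1})$, so we keep $\B$.

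Let $i$ be a fold and let $\B$ be the set for $i-1$. Write $v=v_{i-1}$, $a=a_{i-1}$ and $\beta=v\alpha_{s_i}$, and let $t$ be the reflection in $\beta$. Then $v_i=tv$ and $a_i=ta$. Moreover, for $\xi\in\B$,
$$1,v\in H_\beta,\quad a,tv\notin H_\beta,\qquad 1,a\in H_\xi,\quad v,tv\notin H_\xi.$$
In particular $\xi$ crosses $\beta$, and so does $t\xi$. Call a root \emph{good} if its half-space contains $1$ and $ta$, but neither $v$ nor $tv$. We shall choose good roots $\xi'\in\{\xi,t\xi\}$ such that $(\xi',\eta')<1$ for distinct $\xi,\eta\in\B$. Then $H_{\xi'}$ and $H_{\eta'}$ are not nested by (R1). Since both contain $1$ and miss $v$, the roots $\xi'$ and $\eta'$ cross. Together with $\beta$, the $\xi'$ thus form the required set for $i$.

Put $\xi^*=\xi$ if $(\xi,\beta)\geq0$, and $\xi^*=t\xi$ otherwise. We claim that $\xi^*$ is good. In the first case
$$a^{-1}t\xi=a^{-1}\xi-2(\xi,\beta)a^{-1}\beta>0,$$
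so $ta\in H_\xi$. In the second case $t\xi=\xi-2(\xi,\beta)\beta>0$, so $1\in H_{t\xi}$. The other conditions are immediate.

Say that distinct $\xi,\eta\in\B$ \emph{conflict} if $(t\xi,\eta)\geq1$. We have
$$(t\xi,\eta)=(\xi,\eta)-2(\xi,\beta)(\eta,\beta)\quad\text{and}\quad(\xi,\eta)<1,$$
so a conflict forces $(\xi,\beta)(\eta,\beta)<0$. Hence no three roots conflict pairwise. It also follows that $\xi$ and $\eta$ conflict if and only if $(\xi^*,\eta^*)\geq1$, that is, if and only if $H_{\xi^*}$ and $H_{\eta^*}$ are nested.

Orient every conflicting pair by writing $\xi\prec\eta$ if $H_{\xi^*}\subseteq H_{\eta^*}$. In case of equality choose just one of the two orientations. There is no chain $\xi\prec\eta\prec\zeta$, as its members would conflict pairwise. Define
$$\eta'=\begin{cases}t\eta^*&\text{if $\xi\prec\eta$ for some $\xi\in\B$,}\\ \eta^*&\text{otherwise.}\end{cases}$$
In the first case exactly one of $\xi^*,\eta^*$ was obtained by reflection. So $H_{\eta^*}=H_{\xi^*}\cup H_{\eta^*}$ contains $1,a,t$ and $ta$, and therefore $t\eta^*$ is good as well.

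Finally, $(\xi',\eta')$ is one of the numbers $(\xi,\eta)$ and $(t\xi,\eta)$. If $\xi$ and $\eta$ do not conflict, both numbers are less than $1$. If $\xi\prec\eta$, then $(\xi',\eta')=(\xi^*,t\eta^*)=(\xi,\eta)<1$.
\end{proof}

For Theorem \ref{thm-centre} we need to understand $M(u,u')$ when $u$ and $u'$ have no common descent. The following lemmas are close to results of Caprace \cite{Cap1} on chains of roots. We give direct proofs.

\begin{lemma}\label{lem-discrete}
Every bounded interval contains only finitely many of the numbers $(\alpha,\beta)$ with $\alpha,\beta\in\Phi$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the finite set of all $|(\alpha,\beta)|$ with $\alpha,\beta\in\Phi_J$ and $|J|\leq2$. The non-zero coefficients of the positive roots in such a $\Phi_J$ are integers if $W_J$ is infinite. The remaining ones form a finite set $\Lambda$ of numbers $\sin(k\pi/m)/\sin(\pi/m)\geq1$. Let $\Gamma$ be the smallest set which contains $0$ and $\Gamma_0$ and is closed under addition and under multiplication by $\Lambda$. It meets each bounded interval in a finite set. By $W$-invariance it suffices to show that $|(\beta,\alpha_s)|\in\Gamma$ for $\beta\in\Phi^+$ and $s\in S$.

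We use induction on the depth $\min\{\ell(w):w\beta<0\}$. Recall from \cite{BH} that $r\in S$ lowers the depth of a positive root $\beta\neq\alpha_r$ if $(\beta,\alpha_r)>0$. As $(\beta,\beta)=1$, there is an $r$ with $(\beta,\alpha_r)>0$. Put $J=\{r,s\}$. If $\beta\in\Phi_J$, we are done. Otherwise $W_J\beta\subseteq\Phi^+$. An element $\beta_0=w\beta$ of minimal depth in this orbit has smaller depth than $\beta$, and $(\beta_0,\alpha_j)\leq0$ for $j\in J$. Writing $w\alpha_s=\pm\sum_{j\in J}c_j\alpha_j$ with $c_j\geq0$, we get
$$|(\beta,\alpha_s)|=|(\beta_0,w\alpha_s)|=\sum_{j\in J}c_j|(\beta_0,\alpha_j)|\in\Gamma.\qedhere$$
\end{proof}

\begin{lemma}\label{lem-affine}
There is a finite set $\Psi\subseteq\Phi^+$ with the following property. If $u,u'\in W$ have no common descent, then every root in $M(u,u')\smallsetminus\Psi$ lies in $\Phi_J$ for some irreducible affine $J\subseteq S$ with $|J|\geq3$.
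\end{lemma}

\begin{proof}
Let $\eta\in M(u,u')$. We claim that
\begin{equation}\label{eq-small}
(\eta,\alpha_s)<1\quad\text{for all $s\in S$.}
\end{equation}
Otherwise $H_\eta$ and $H_{\alpha_s}$ are nested. If $H_\eta\subseteq H_{\alpha_s}$, then $s\notin H_\eta$ and so $\eta=\alpha_s$. Thus in any case $H_{\alpha_s}\subseteq H_\eta$, and $s$ is a descent of both $u$ and $u'$. This proves the claim. Note that no positive root of a subsystem of type $\tilde A_1$ satisfies (\ref{eq-small}).

Let $\Psi$ be the set of positive roots which satisfy (\ref{eq-small}) and lie in no $\Phi_J$ with $J$ irreducible affine. Suppose that $\Psi$ is infinite. By Lemma \ref{lem-discrete}, a sequence of distinct roots in $\Psi$ has a subsequence along which each $(\,\cdot\,,\alpha_s)$ is non-increasing. So there are $\eta\neq\eta'$ in $\Psi$ such that $\nu=\eta'-\eta$ satisfies $(\nu,\alpha_s)\leq0$ for all $s$. Pairing $\nu$ with the positive roots $\eta'$ and $\eta$ gives
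$$1=(\eta',\eta')\leq(\eta,\eta')\leq(\eta,\eta)=1.$$
Hence $(\nu,\eta)=(\nu,\eta')=0$, and therefore $(\nu,\alpha_s)=0$ for all $s$ in the union $J$ of the supports of $\eta$ and $\eta'$. The two supports meet because $(\eta,\eta')>0$, so $J$ is connected.

The reflection in $\eta+(n+1)\nu$ maps $\eta+n\nu$ to $-(\eta+(n+2)\nu)$. So $\eta+n\nu$ is a root for every $n\geq0$, and hence all non-zero coefficients of $\nu$ have the same sign. By the Perron--Frobenius theorem, the Gram matrix of $J$ is then positive semi-definite and singular. Thus $J$ is irreducible affine, which contradicts $\eta\in\Psi$.
\end{proof}

For $J\subseteq S$ let $J^\perp$ be the set of $s\in S\smallsetminus J$ which commute with all of $J$. Roots in $\Phi_{J^\perp}$ are fixed by $W_J$.

\begin{lemma}\label{lem-wide}
There are constants $L_1,L_2$ such that the following hold for all irreducible affine $J\subseteq S$ and all $u,u'\in W$.
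\begin{enumerate}
\item If $\ell(u_J^{-1}u'_J)\geq L_1$, then $M(u,u')\subseteq\Phi_J\cup\Phi_{J^\perp}$.
\item If $u,u'$ have no common descent and $|M(u,u')\cap\Phi_J|\geq L_2$, then $\ell(u_J^{-1}u'_J)\geq L_1$, and $M(u,u')$ contains a root with support $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many $J$, so we may fix one. The radical of the form on the span of $\Phi_J$ is spanned by a vector $\nu=\sum_{j\in J}c_j\alpha_j$ with all $c_j>0$, and $\Phi_J$ is finite modulo $\RR\nu$. We have $(\nu,\alpha_s)\leq0$ for all $s$, with equality exactly for $s\in J\cup J^\perp$. As supports are connected, every root orthogonal to $\nu$ lies in $\Phi_J\cup\Phi_{J^\perp}$.

(i) Let $\eta\in M(u,u')\smallsetminus\Phi_J$. Then $H_\eta$ contains $u_J$ and $u'_J$, but neither $u$ nor $u'$. There are $\ell(u_J^{-1}u'_J)$ positive roots in $\Phi_J$ which separate $u_J$ from $u'_J$. Each of them also separates $u$ from $u'$, and therefore crosses $\eta$. By (R1) and Lemma \ref{lem-discrete}, their inner products with $\eta$ lie in a fixed finite set. If $L_1$ is large enough, two of these roots are congruent modulo $\RR\nu$ and have the same inner product with $\eta$. Hence $(\eta,\nu)=0$.

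(ii) Let $W_J$ act as a Euclidean reflection group whose fundamental domain is a compact simplex with barycentre $z$. If $\ell(u_J^{-1}u'_J)<L_1$, then $u_Jz$ and $u'_Jz$ are at distance at most some $\rho=\rho(L_1)$. Since $u_J$ and $u'_J$ have no common descent, no wall of the simplex separates $z$ from both points. So $u_Jz$ lies in the compact simplex obtained by moving every wall outwards by $\rho$. This bounds $\ell(u_J)$, which is at least $|M(u,u')\cap\Phi_J|$. The first assertion follows for large $L_2$. So does the second, because the proper subsets of $J$ generate finite groups and hence support only finitely many roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-centre}]
Put $E_0=|\Psi|+2^{|S|}L_2$ and $E=\max(N,2E_0)$. We walk from $a$ towards $b$ as long as this also appears to lead towards $c$. More precisely, put $m_0=a$. If $\delta(m_{i-1},b)$ and $\delta(m_{i-1},c)$ have a common descent $s_i$, let $m_i$ be the chamber $s_i$-adjacent to $m_{i-1}$ which is closer to $b$. The process stops at a chamber $m=m_r\in[a,b]_0$, and the word $s_1\cdots s_r$ is reduced.

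The elements $w_i=\delta(m_i,c)$ satisfy the hypothesis of Proposition \ref{prop-folds}, and their length drops by one at every step which is not a fold. Hence $d(m,c)\leq d(a,c)-r+N$, that is, $m\in[a,c]_N$. It remains to find a Euclidean residue through $m$ which meets $[b,c]_E$.

The elements $u=\delta(m,b)$ and $u'=\delta(m,c)$ have no common descent. Put $M=M(u,u')$. Let $J_1,\dots,J_k$ be those irreducible affine subsets of $S$ of rank at least $3$ for which $|M\cap\Phi_{J_i}|\geq L_2$; possibly $k=0$. By Lemma \ref{lem-wide}, $M$ is contained in $\Phi_{J_i}\cup\Phi_{J_i^\perp}$ for each $i$, and it contains a root with support $J_j$ for each $j$. One irreducible affine set cannot properly contain another, so $J_j\subseteq J_i^\perp$ for $j\neq i$. Thus $J=J_1\cup\dots\cup J_k$ is Euclidean, and Lemma \ref{lem-affine} gives
\begin{equation}\label{eq-rest}
|M\smallsetminus\Phi_J|\leq E_0.
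\end{equation}

Let $R$ be the $J$-residue of $m$, and put $b'=p_Rb$ and $c'=p_Rc$. With $x=\delta(b',b)$, $y=\delta(c',c)$ and $g=\delta(b',c')\in W_J$ we have
$$u=u_Jx,\qquad u'=u'_Jy,\qquad\delta(b',c)=gy.$$
By (\ref{eq-subword}), $u_J^{-1}u'_J$ is given by a subword of a reduced word for $g$. Since $W_J$ is the direct product of the $W_{J_i}$, the component $g_i$ of $g$ in $W_{J_i}$ satisfies
$$\ell(g_i)\geq\ell(u_{J_i}^{-1}u'_{J_i})\geq L_1,$$
where the second inequality is Lemma \ref{lem-wide}\,(ii).

Now $x_{J_i}=1$ and $(gy)_{J_i}=g_i$, so Lemma \ref{lem-wide}\,(i) applies to the pair $x,gy$ for each $i$. Let $\eta\in M(x,gy)$. As $\Inv(x)$ does not meet $\Phi_J$, we have $\eta\notin\Phi_J$, and so $\eta\in\Phi_{J_i^\perp}$ for all $i$. Thus $\eta$ is fixed by $W_J$. Consequently
$$u^{-1}\eta=x^{-1}\eta<0\quad\text{and}\quad u'^{-1}\eta=y^{-1}\eta=(gy)^{-1}\eta<0.$$
We have shown that $M(x,gy)\subseteq M\smallsetminus\Phi_J$. By (\ref{eq-rest}) and (\ref{eq-excess}), the chamber $b'\in R$ lies in $[b,c]_{2E_0}$.
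\end{proof}

\end{document}
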